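\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\db}{\bar\partial}
\newcommand{\h}{\mathbf h}
\newcommand{\I}{\mathbf I}
\newcommand{\V}{\mathbf V}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\numberwithin{equation}{section}

\begin{document}
\title[Matveev's problem]{Matveev's problem and an Efimov effect for the KdV equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the large-time behavior of the KdV solution with initial data $Ax^{-1}\sin 2\omega x$, for every coupling constant $A$, on every ray $x/t=\mathrm{const}$ except the resonant one, and throughout the front $x=O(t^{1/3})$. A transition occurs at $|A|=\sqrt2|\omega|$. Up to this value the front is self-similar and is described by Painlev\'e XXXIV with a parameter depending on $A$. Beyond it the rescaled front has no limit. It becomes periodic in $\log t$ and emits a geometric sequence of solitons forever, while the collisionless shock disappears. The results hold for finite sums of Wigner--von Neumann tails. The proof is a steepest descent argument that uses no scattering data at the spectral singularities.
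\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the behavior as $t\to+\infty$ of the solution of
\begin{equation}\label{kdv}
\partial_tq-6q\partial_xq+\partial_x^3q=0,\qquad q(x,0)=q_0(x),
\end{equation}
when $q_0$ oscillates and decays like $1/x$. For short-range data the answer is classical \cite{AS,DZ,DVZ,GT}. From right to left one sees finitely many solitons, a self-similar Painlev\'e front of width $t^{1/3}$, generically a collisionless shock, and radiation of size $t^{-1/2}$.

Matveev asked what replaces this picture for the Wigner--von Neumann (WvN) profile
\begin{equation}\label{mat}
q_0(x)=Ax^{-1}\sin2\omega x .
\end{equation}
He stressed that the number of negative eigenvalues of $\mathbb L=-\partial_x^2+q_0$ may be finite or infinite, depending on $A$. His question is quoted in \cite{Ry}; see \cite{Ma} for its background. There are two obstacles. The Jost solutions are singular at the momenta $\pm\omega$, and the scattering data need not determine the potential. Moreover, eigenvalues can accumulate at zero energy, which is the energy that governs the front.

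Inverse scattering for special WvN tails goes back to Novikov and Khenkin \cite{NK}. Grudsky and Rybkin \cite{GR} treat small coupling, and a transform for square-integrable data is the subject of the recent preprint \cite{L2}. The work closest to ours is Rybkin's case study \cite{Ry}. For an explicit family supported on a half-line and free of eigenvalues, it finds decay of order $(\log t/t)^{1/2}$ on the resonant ray $x=-12\omega^2t$. Infinite soliton trains are treated by Eckhardt \cite{Ec} for integrable reflectionless data. We know of no earlier description of the front or the radiation for \eqref{mat}.

We treat all $A$, with no spectral assumptions, and all rays but the resonant one. The main finding concerns $|A|>\sqrt2|\omega|$. There the solution approaches a solution of KdV that is invariant under a \emph{discrete} group of dilations only. This is a dynamical counterpart of the Efimov effect \cite{Ef}, in which a supercritical inverse-square attraction produces a geometric sequence of bound states.

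The method is as follows. Momentum $k$ reaches the point $(x,t)$ from the point $\ell=x+12k^2t$. Near the real axis we therefore replace the Jost solutions by solutions normalized at $\ell$, and we join these to the Weyl solutions away from the axis. This gives an exact $\db$-problem with bounded coefficients, whatever happens at $\pm\omega$ and $0$. Several ingredients are borrowed. Solutions normalized at a finite point were used to bypass spectral singularities by Zhou \cite{Zh} and by Bilman and Miller \cite{BM}. The $\db$ form of steepest descent is from \cite{MM,DM}, the normal form is of Harris--Lutz type \cite{HL}, and poles are handled as in \cite{GT}. Weyl functions also serve as data in Kotani's construction of the flow \cite{Ko}.

Section~\ref{s2} fixes notation and Section~\ref{s3} states the results. Sections~\ref{s4} and~\ref{s5} study $\mathbb L$. The $\db$-problem is set up in Section~\ref{s6} and applied to the solitons in Section~\ref{s7}. Sections~\ref{s8} and~\ref{s9} treat the front, and Section~\ref{s10} the radiation. Section~\ref{s11} lists what is not covered.

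\section{Notation and auxiliaries}\label{s2}

We write $k=\xi+i\eta$, $\theta=kx+4k^3t$, $\sigma_3=\operatorname{diag}(1,-1)$ and $W(f,g)=fg'-f'g$. Rows and matrices are in boldface. For a matrix,
\[
\mathbf E=O_y(\delta)\quad\text{means}\quad\|e^{-iky\sigma_3}\mathbf Ee^{iky\sigma_3}\|\le C\delta .
\]
With $dA$ denoting area measure, set
\[
\mathcal Cv(k)=\frac1\pi\int\frac{v(z)}{k-z}\,dA(z),\qquad
\|v\|_*=\sup_k\int\frac{|v(z)|}{|k-z|}\,dA(z)\lesssim\|v\|_1^{1/2}\|v\|_\infty^{1/2}.
\]

Our data are real and lie in $H^\infty=\bigcap_m H^m(\R)$, so $q\in C^\infty(\R;H^\infty)$ \cite{BS}. Let $\mathcal S_k=\mathcal S_{-k}$ be the space of solutions of $\mathbb L\phi=k^2\phi$. We apply $\db=\partial/\partial\bar k$ to their Cauchy data at a fixed point. The choice of point is immaterial, since transfer matrices are entire. Each $\phi\in\mathcal S_k$ extends uniquely to a solution of
\begin{equation}\label{lax}
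\phi_{xx}=(q-k^2)\phi,\qquad \phi_t=-q_x\phi+(2q+4k^2)\phi_x .
\end{equation}
Put $\Lambda\phi=\phi(x,t)$. For fixed $(x,t)$ this functional is entire in $k^2$, and it is $O(e^{C|k|^3})$ by Gronwall's inequality.

Let $\psi_\pm\sim e^{\pm iky}$, $y\to\pm\infty$, be the Jost solutions (Lemma~\ref{jost}), and let $T=2ik/W(\psi_-,\psi_+)$. At real $k$ where they exist, $R$ is defined by $T\psi_-=\overline{\psi_+}+R\psi_+$, and $|R|^2+|T|^2=1$. The negative eigenvalues are $-\kappa_n^2$, with $\kappa_1>\kappa_2>\cdots$, and $c_n=\|\psi_+(\cdot,i\kappa_n)\|_2^{-1}$. The resolvent kernel is $-T\psi_-\psi_+/2ik$, so
\begin{equation}\label{res}
\operatorname*{Res}_{k=i\kappa_n}T\psi_-=ic_n^2\psi_+(\cdot,i\kappa_n).
\end{equation}

We use two standard facts. Weyl solutions remain Weyl solutions under \eqref{lax} \cite{LY}. As $k\to\infty$ in a cone $\eta\ge c|k|$, their logarithmic derivatives are $\pm ik\pm q/2ik+q_x/4k^2+O(k^{-3})$, locally uniformly in $(x,t)$ \cite{DL}. Inserting this in \eqref{lax} gives, in such cones and for fixed $x,t,y$,
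\begin{equation}\label{high}
\begin{gathered}
e^{\mp i\theta}\Lambda\psi_\pm=e^{\mp iky}\psi_\pm(y)\,(1+O(1/k)),\\
T\,\Lambda\psi_-\,\Lambda\psi_+=1+\frac{q(x,t)}{2k^2}+O(k^{-3}).
\end{gathered}
\end{equation}

\section{The class of initial data and main results}\label{s3}

Throughout, $q_0\in H^\infty$ is real and
\begin{equation}\label{class}
q_0(x)=\frac{p(x)}x+\frac{\tilde p(x)}{x^2}+O(|x|^{-3}),\qquad x\to\pm\infty.
\end{equation}
Here $p=\sum_jp_je^{2i\omega_jx}\not\equiv0$ and $\tilde p$ are real trigonometric polynomials with zero mean and arbitrary real frequencies. Put
\[
\Omega=\{\omega_j\}=-\Omega,\qquad \mu=-\sum_j\frac{|p_j|^2}{4\omega_j^2},\qquad \nu=\sqrt{\tfrac14+\mu}.
\]
Either $0\le\nu<\frac12$, or $\nu=is$ with $s>0$. We call the second case \emph{supercritical}. For \eqref{mat} we have $\mu=-A^2/8\omega^2$.

\begin{theorem}[The front]\label{front}
There is a real-analytic solution $Q$ of the KdV equation on $\R\times(0,\infty)$ such that, for every $C>0$,
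\[
\sup_{|x|\le Ct^{1/3}}|q(x,t)-Q(x,t)|=o(t^{-2/3}),\qquad t\to+\infty .
\]
It is determined by the explicit Riemann--Hilbert problem of Section~\ref{s8}.
\begin{enumerate}
\item If $\mu\ge-\frac14$, then $Q=(3t)^{-2/3}U(x/(3t)^{1/3})$, and $v(z)=2U(z)+z$ solves the Painlev\'e XXXIV equation
\begin{equation}\label{p34}
2vv''=(v')^2-4\nu^2+2v^2(v-z).
\end{equation}
\item If $\mu<-\frac14$, then $Q=t^{-2/3}\,\mathcal U(x/t^{1/3},\log t)$, where $\mathcal U$ has period $3\pi/s$ in its second variable. For all $X$ outside a discrete set, $\mathcal U(X,\cdot)$ is not constant, so $t^{2/3}q(Xt^{1/3},t)$ has no limit.
\end{enumerate}
\end{theorem}

\begin{theorem}[The soliton train]\label{sol}
There are constants $C,C_1$ such that, for $t\ge1$ and $x\ge C_1t^{1/3}$,
\[
\Big|q(x,t)+2\sum_n\kappa_n^2\operatorname{sech}^2\big(\kappa_n(x-4\kappa_n^2t-x_n)\big)\Big|\le C\,\frac{\log(x^3/t)}{\sqrt{xt}},
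\]
where
\[
x_n=\frac1{2\kappa_n}\log\Big(\frac{c_n^2}{2\kappa_n}\prod_{m<n}\Big(\frac{\kappa_m-\kappa_n}{\kappa_m+\kappa_n}\Big)^2\Big).
\]
The sum is infinite exactly in the supercritical case, and then $\kappa_{n+2}/\kappa_n\to e^{-\pi/s}$.
\end{theorem}

\begin{theorem}[The radiation]\label{rad}
Fix $c_*>0$. Let $x=-12k_0^2t$ with $0<k_0\le1/c_*$ and $\dist(k_0,\Omega)\ge c_*$. If $\mu\ge-\frac14$, assume also that $k_0\ge c_*$. Then, uniformly as $tk_0^3\to\infty$,
\[
q(x,t)=\sqrt{\frac{4ak_0}{3t}}\,\sin\big(16tk_0^3-a\log(192tk_0^3)+\delta_0\big)+o\Big(\sqrt{\frac{k_0}t}\Big).
\]
Here $a=-\frac1\pi\log|T(k_0)|$ is bounded, and $\delta_0=\frac\pi4-\arg R(k_0)+\arg\Gamma(ia)+2\vartheta$, with $\vartheta=\vartheta(k_0)$ defined in \eqref{Bloc}.
\end{theorem}

\begin{remark}
The error in Theorem~\ref{sol} is scale invariant, and it is $o(t^{-2/3})$ when $x/t^{1/3}\to\infty$. For supercritical data \eqref{mat}, the three theorems therefore cover the whole half-line $x\ge-(12\omega^2-\varepsilon)t$. In particular there is no collisionless shock. By time $t$ the front has released $\frac{2s}{3\pi}\log t+O(1)$ solitons.
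\end{remark}

\begin{remark}
The threshold $\mu=-\frac14$ for infinitely many eigenvalues and their logarithmic counting law are known for single-frequency tails; see \cite{Re} and its references, and \cite{KS} for inverse-square tails. In terms of $\gamma=|A/4\omega|$ the threshold is $\gamma=1/\sqrt8$. The value $\sqrt{1/2}$ quoted in \cite{Ry} is the threshold for $|A/2\omega|$.
\end{remark}

\section{Local bases and Weyl solutions}\label{s4}

For small $\epsilon>0$ let $\Delta=\{k:\dist(k,\Omega)<\epsilon\}$ and $d=\min\{1,\max\{\epsilon,\dist(k,\Omega)\}\}$. Define
\[
u(y,k)=e^{iky}\Big(1+\frac1y\sum_j\alpha_j(k)e^{2i\omega_jy}\Big),\qquad
\alpha_j=-\frac{p_j}{4\omega_j}\,\frac{\bar k+\omega_j}{\max\{|k+\omega_j|,\epsilon\}^2}.
\]
Let $h_y(k)\in\mathcal S_k$ have the same Cauchy data at the point $y$ as $u(\cdot,k)$, and put $\h_y=(h_y(-k),h_y(k))$.

\begin{lemma}\label{basis}
If $k\ne0$ and $|y|d$ is large, then $\h_y$ is a basis of $\mathcal S_k$. Uniformly in $\epsilon$,
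\[
\partial_y\h_y=\h_y\,O_y\Big(\frac1{|k|\,d\,y^2}+\frac{1_\Delta}{|y|}\Big),\qquad
\db\h_y=\h_y\,O_y\Big(\frac{1_\Delta}{\epsilon^2|y|}\Big).
\]
\end{lemma}

\begin{proof}
We have $|\alpha_j|\lesssim d^{-1}(1+|k|)^{-1}$ and $|\db\alpha_j|\lesssim\epsilon^{-2}1_\Delta$. Hence
\[
\mathcal R:=(\mathbb L-k^2)u=e^{iky}\Big(\frac1y\sum_j\big(4\omega_j(k+\omega_j)\alpha_j+p_j\big)e^{2i\omega_jy}+O\big(d^{-1}y^{-2}\big)\Big).
\]
The sum is bounded and vanishes off $\Delta$. Writing $u(y,\pm k)=e^{\pm iky}v_\pm$, we get
\[
W_0:=W(u(\cdot,-k),u(\cdot,k))=2ikv_-v_++v_-v_+'-v_-'v_+=2ik\big(1+O(d^{-1}|y|^{-1})\big).
\]
For small $k$ this uses that $v_-v_+'-v_-'v_+$ is odd and holomorphic in $k$. The solution $\partial_yh_y(k)$ has data $(0,-\mathcal R)$ at $y$. It therefore equals
\[
\mathcal RW_0^{-1}\big(u(y,k)h_y(-k)-u(y,-k)h_y(k)\big),
\]
which gives the first formula. The second follows by expanding the data of $\db u$ in the same basis.
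\end{proof}

Call $k$ \emph{regular} if $\eta\ge c|k|$ and $\dist(k^2,\sigma(\mathbb L))\ge c|k|^2$. Constants may depend on $c>0$. Put $y_0=C_0(1+1/|k|)$ with $C_0$ large.

\begin{lemma}\label{jost}
Let $\eta\ge0$, $k\ne0$ and $\dist(k,\Omega)\ge c>\epsilon$. Then $\psi_\pm$ exist. For $y\ge y_0$, $\psi_+$ is the second entry of a row $\h_y(\I+O_y(|ky|^{-1}))$. For $y\le-y_0$, $\psi_-$ is the first entry of such a row. If $k$ is regular, then
\begin{equation}\label{match}
\h_y\big(\I+O_y(|ky|^{-1}+e^{-\eta|y|})\big)=
\begin{cases}(T\psi_-,\psi_+),&y\ge2y_0,\\ (\psi_-,T\psi_+),&y\le-2y_0.\end{cases}
\end{equation}
For regular $k$ the term $e^{-\eta|y|}$ is $O(|ky|^{-1})$.
\end{lemma}

\begin{proof}
By reflection it suffices to consider $y>0$. Write a solution as $\h_ye^{iky\sigma_3}\mathbf c(y)$. By Lemma~\ref{basis}, $\mathbf c'=(-ik\sigma_3+\mathbf E)\mathbf c$ with $\|\mathbf E\|\lesssim1/(|k|y^2)$. We obtain $\psi_+$ from $\mathbf c=e^{iky}\mathbf n$, where
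\[
\mathbf n(y)=\binom01-\int_y^\infty\operatorname{diag}(e^{2ik(z-y)},1)\,\mathbf E\mathbf n\,dz .
\]
We obtain a second solution $\tilde\psi$ from $\mathbf c=e^{-iky}\mathbf n$, where
\[
n_1=1-\int_y^\infty(\mathbf E\mathbf n)_1\,dz,\qquad n_2=\int_{y_0}^ye^{2ik(y-z)}(\mathbf E\mathbf n)_2\,dz .
\]
Both equations are contractions on $[y_0,\infty)$. Splitting the last integral at $y/2$ gives $|n_2|\lesssim|ky|^{-1}+e^{-\eta y}$. Since $W(\tilde\psi,\psi_+)=2ik$, we have $T\psi_-=\tilde\psi+\mathsf r\psi_+$ for some number $\mathsf r$. Thus \eqref{match} holds whenever
\begin{equation}\label{rbound}
|\mathsf r|\lesssim e^{2\eta y_0}.
\end{equation}
Let $k$ be regular, $y_1=y_0+1/|k|$ and $I=(y_0,y_1)$. The operator $1_I(\mathbb L-k^2)^{-1}1_{(y_1,\infty)}$ has rank one and norm $O(|k|^{-2})$. Hence
\[
\|T\psi_-\|_{L^2(I)}\|\psi_+\|_{L^2(y_1,\infty)}\lesssim1/|k|.
\]
As $|\psi_+(y)|\asymp e^{-\eta y}$, both $T\psi_-$ and $\tilde\psi$ are $O(|k|^{-1/2}e^{\eta y_0})$ in $L^2(I)$. Also $\|\psi_+\|_{L^2(I)}\asymp|k|^{-1/2}e^{-\eta y_0}$. This proves \eqref{rbound}.
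\end{proof}

\section{Low energies}\label{s5}

\subsection*{Zero energy}
Let $P=\sum_j\alpha_j(0)e^{2i\omega_jy}$. Then $P''=p$, and the mean of $pP$ is $\mu$. Choose a real trigonometric polynomial $S$ with $S''=\tilde p+pP+2P'-\mu$. Choose a smooth $v_0>0$ equal to $1+P/y+S/y^2$ for large $|y|$. Direct substitution gives
\[
V_0:=v_0\,\mathbb Lv_0=\mu y^{-2}+O(|y|^{-3}).
\]
For $\phi\in\mathcal S_k$ put $w=\phi/v_0$ and $w^{[1]}=v_0^2w'$. Then
\begin{equation}\label{sys}
w'=v_0^{-2}w^{[1]},\qquad (w^{[1]})'=(V_0-k^2v_0^2)w .
\end{equation}
At $k=0$ the column $\mathbf w=(y^{-1/2}w,y^{1/2}w^{[1]})^{\mathsf T}$ satisfies
\[
y\mathbf w'=(\mathbf A+\mathbf E)\mathbf w,\qquad \mathbf A=\mat{-1/2}1\mu{1/2},\qquad \mathbf E=O(1/y).
\]
The eigenvalues of $\mathbf A$ are $\pm\nu$, and $2\operatorname{Re}\nu<1$. So the equation
\[
\mathbf U(y)=\I-\int_y^\infty(y/z)^{\mathbf A}\mathbf E(z)\mathbf U(z)(z/y)^{\mathbf A}\,\frac{dz}z
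\]
is a contraction for large $y$. It gives a fundamental matrix $\mathbf Uy^{\mathbf A}=(\I+O(1/y))y^{\mathbf A}$.

Let $\mathcal E$ be the space of solutions of $e''=\mu y^{-2}e$ on $y>0$. We have shown that each $e\in\mathcal E$ determines a unique $\phi_e^+\in\mathcal S_0$ with $\phi_e^+(y)=e(y)+o(1)$ at $+\infty$. Likewise it determines $\phi_e^-$ with $\phi^-_e(-y)=e(y)+o(1)$. Define the \emph{connection map} $\mathsf M:\mathcal E\to\mathcal E$ by $\phi^-_e=\phi^+_{\mathsf Me}$. It is real, and comparison of Wronskians gives $\det\mathsf M=-1$. For $\nu\ne0$ put $e_\pm=y^{1/2\pm\nu}$ and write
\[
\mathsf Me_+=m_1e_++m_2e_-,\qquad \mathsf Me_-=m_3e_++m_4e_-.
\]
In the supercritical case $m_4=\bar m_1$, $m_3=\bar m_2$ and $|m_2|^2=1+|m_1|^2$.

\subsection*{The limiting data}
Let $\mathcal B_K$ be the solution space of $-\Phi''+\mu Y^{-2}\Phi=K^2\Phi$ on $Y>0$. With $\varkappa=-iK$ and modified Bessel functions $\mathrm I_\nu,\mathrm K_\nu$, it contains
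\[
\Psi=\sqrt{2\varkappa Y/\pi}\,\mathrm K_\nu(\varkappa Y),\qquad J_\pm=\sqrt{2\pi\varkappa Y}\,\mathrm I_{\pm\nu}(\varkappa Y),
\]
and $J_--J_+=2\sin(\pi\nu)\Psi$. Put $\zeta=\frac{\Gamma(1-\nu)}{\Gamma(1+\nu)}(\varkappa/2)^{2\nu}$ and $\Phi=J_++\beta\Psi$, where
\begin{equation}\label{beta}
\beta(K)=2\sin\pi\nu\times\begin{cases}
\dfrac{\zeta(m_4-m_2\zeta)}{m_3+(m_4-m_1)\zeta-m_2\zeta^2},&\nu=is,\\[2mm]
m_4^2/(1+m_4^2),&0<\nu<\frac12,\ m_3=0,\\
0,&\text{otherwise}.
\end{cases}
\end{equation}
For $K>0$ we have $J_\pm(-K)=ie^{\pm i\pi\nu}J_\pm(K)$. Therefore (by continuity in $\nu$ if $\nu=0$)
\begin{equation}\label{Rinf}
\Phi(K)=\Psi(-K)+R_\infty(K)\Psi(K),\qquad R_\infty=\beta-ie^{-i\pi\nu}.
\end{equation}
The first identity extends to $K<0$ with $R_\infty(-K)=\overline{R_\infty(K)}$.

Suppose $\nu=is$. Then $|\zeta|=1$ exactly when $\varkappa>0$. On this circle the denominator in \eqref{beta} equals $-2i\zeta\,(\im(m_2\zeta)+\im m_1)$. Since $|m_2|>|m_1|$, its two roots are distinct and unimodular, and the numerator does not vanish at them. So $\beta$ has simple poles $iK_n$, $n\in\mathbb Z$, with
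\[
K_{n+2}=K_n/\lambda_0,\qquad \lambda_0=e^{\pi/s}.
\]
Write the residues as $iC_n^2$. In the other cases there are no poles.

Call $\lambda>0$ \emph{admissible} if $\mu\ge-\frac14$, or if $\mu<-\frac14$ and $\lambda\in\lambda_0^{\mathbb Z}$. Identify $\mathcal S_{K/\lambda}$ with $\mathcal B_K$ by matching $(w,\lambda w^{[1]})$ at $y=\lambda$ with Cauchy data at $Y=1$. Let $H_Y(K)\in\mathcal B_K$ have data $e^{iKY}(1,iK)$ at $Y$, and put $\mathbf H_Y=(H_Y(-K),H_Y(K))$.

\begin{lemma}\label{low}
Let $k=K/\lambda$ and let $\lambda\to\infty$ through admissible values. All limits below are locally uniform.
\begin{enumerate}
\item $\h_{\lambda Y}\to\mathbf H_Y$ for $K\in\C$ and $Y>0$.
\item $(T\psi_-,\psi_+)\to(\Phi,\Psi)$ in $\C^+\setminus\{iK_n\}$. Also $|R_\infty|\le1$ on $\R\setminus\{0\}$.
\item If $\mu\ge-\frac14$, there are finitely many $\kappa_n$. Otherwise, for a suitable labelling of the $K_n$, we have $\lambda_0^j\kappa_{n+2j}\to K_n$ and $\lambda_0^jc_{n+2j}^2\to C_n^2>0$.
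\item In the supercritical case $1/T(K/\lambda)$ converges in $\C^+$ to a function whose zeros are the $iK_n$, all simple. The change of basis from $\h_{-\lambda Y}$ to $\h_{\lambda Y}$ stays locally bounded for $K\ne0$, $Y>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the variable $Y=y/\lambda$, system \eqref{sys} converges on $Y>0$ to the Bessel system. For $|k|\lesssim1/y$, both $e^{-iky}u-v_0$ and its $y$-derivative are $O(y^{-2})$. This proves (1). By (1) and Lemma~\ref{jost}, $\psi_+$ is bounded in $\mathcal B_K$ and each of its limit points is asymptotic to $e^{iKY}$. So $\psi_+\to\Psi$. The same holds for $\psi_-$ on the reflected half-line.

It remains to carry $\psi_-$ across the origin. Let $\mathsf D_\lambda e=e(\lambda\,\cdot)$ and $\mathsf M_\lambda=\mathsf D_\lambda\mathsf M\mathsf D_\lambda^{-1}$. Let $\phi^\pm_{e,\lambda}\in\mathcal S_k$ have the same data at $y=0$ as $\phi^\pm_{\mathsf D_\lambda^{-1}e}$. Then
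\[
\phi^-_{e,\lambda}=\phi^+_{\mathsf M_\lambda e,\lambda}.
\]
By the form of the fundamental matrix, $\phi^\pm_{\mathsf D_\lambda^{-1}e}(\pm\lambda Y)$ is bounded on each interval $[0,Y_1]$, uniformly in $\lambda$. For $Y>0$ it converges to $e(Y)$, together with its rescaled quasi-derivative. Variation of constants with respect to two such solutions gives a Volterra equation in $Y$ for $\phi^\pm_{e,\lambda}$. Its kernel is $K^2$ times a bounded, pointwise convergent function. Hence $\phi^\pm_{e,\lambda}$ converges, on its own half-line, to the Frobenius solution $E_e\in\mathcal B_K$ with leading term $e$ at $Y=0$.

Write $\Psi=E_{e_\Psi}$. It follows that $\psi_-=\phi^-_{e_\lambda,\lambda}$ with $e_\lambda\to e_\Psi$. If $n_\lambda\mathsf M_\lambda\to\mathsf M_\infty$ for some scalars $n_\lambda$, then $n_\lambda\psi_-\to E_{\mathsf M_\infty e_\Psi}$ on the right half-line. For $\nu\ne0$ the Bessel series give $e_\Psi\propto e_--\zeta e_+$ and
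\begin{equation}\label{comb}
E_{\mathsf Me_\Psi}\propto(m_3-m_1\zeta)J_++\zeta(m_4-m_2\zeta)J_- .
\end{equation}
The entries of $\mathsf M_\lambda$ are $m_1,\lambda^{-2\nu}m_2,\lambda^{2\nu}m_3,m_4$. There are three cases.

If $\nu=is$, then $\mathsf M_\lambda=\mathsf M$, and we take $n_\lambda=1$.

If $0<\nu<\frac12$, take $n_\lambda=\lambda^{-2\nu}$ when $m_3\neq0$. When $m_3=0$, take $n_\lambda=1$ and note that $m_1=-1/m_4$.

If $\nu=0$, then $\mathsf D_\lambda=\lambda^{1/2}(1+\mathsf N\log\lambda)$, where $\mathsf N$ maps $y^{1/2}\log y\mapsto y^{1/2}\mapsto0$. Thus
\[
\mathsf M_\lambda=\mathsf M+[\mathsf N,\mathsf M]\log\lambda-\mathsf N\mathsf M\mathsf N\log^2\lambda .
\]
Here $\mathsf{NMN}$ is a multiple of $\mathsf N$. If it vanishes, then $\mathsf M$ is triangular with distinct eigenvalues, and $[\mathsf N,\mathsf M]$ is a nonzero multiple of $\mathsf N$. So we may take $\mathsf M_\infty=\mathsf N$. Since $e_\Psi$ contains the logarithm, $E_{\mathsf Ne_\Psi}$ is a nonzero multiple of $J_+$.

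Now $T\psi_-=2ik\psi_-/W(\psi_-,\psi_+)$ and $W(J_\pm,\Psi)=2iK$. In each case this gives $T\psi_-\to\Phi$, with $\beta$ as in \eqref{beta}. Hurwitz's theorem for $n_\lambda/T(K/\lambda)$, together with \eqref{res}, gives (3). Statement (4) follows from $\mathsf M_\lambda=\mathsf M$, (1) and \eqref{comb}.

Finally, $\im(\psi_-'\overline{\psi_-})=-\im k^2\int_{-\infty}^y|\psi_-|^2\le0$ in the first quadrant. Hence $\im(\Phi'\overline\Phi)\le0$ there. For $K>0$ this expression equals $K(|R_\infty|^2-1)$.
\end{proof}

In all cases there is thus a small $c_0>0$ with
\begin{equation}\label{lac}
\kappa_{n+1}\le(1-10c_0)\kappa_n,\qquad c_n^2\asymp\kappa_n .
\end{equation}
Let $D_n=\{|k-i\kappa_n|<c_0\kappa_n\}$. Consider any finite product $B=\prod(k-i\kappa_n)/(k+i\kappa_n)$ over distinct eigenvalues. By \eqref{lac}, $|B|\asymp1$ outside the discs $\pm D_n$ of its factors, and $|B'(i\kappa_n)|\asymp1/\kappa_n$ at its zeros. These bounds do not depend on the choice of factors. In particular $\kappa_nx_n=O(1)$.

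\section{Deformation and conjugation}\label{s6}

Fix a large $\rho$. We treat two situations together.
\begin{itemize}
\item[(S)] $t\ge1$ and $x\ge C_1t^{1/3}$ with $C_1\gg\rho$. Put $\ell_0=x$. Constants do not depend on $\rho$.
\item[(F)] $x=\lambda X$ and $t=\lambda^3\tau$, with $(X,\tau)$ in a compact subset of $\R\times(0,\infty)$ and $\lambda$ large. Put $\ell_0=\lambda$. Constants may depend on $\rho$ and the compact set.
\end{itemize}
Choose $r\in[\rho/\ell_0,2\rho/\ell_0]$ so that the ring $r\le|k|\le(1+c_0)r$ misses every $D_n$. Let $0\le\chi\le1$ be an even Lipschitz cutoff with $|\nabla\chi|\lesssim1/|k|$ such that
\[
\chi=1\ \text{ if }|k|\le r\text{ or }|\eta|\le|k|\sin\tfrac\pi{16},\qquad
\chi=0\ \text{ if }|k|\ge(1+c_0)r\text{ and }|\eta|\ge|k|\sin\tfrac\pi8 .
\]
Set $\epsilon=(\ell_0+t)^{-1/2}$ and
\[
\ell(k)=\max\{\ell_0,\ x+4t(3\xi^2-\eta^2)\}.
\]
The reason for this choice is the identity $\im\theta=\eta\,(x+4t(3\xi^2-\eta^2))$. On $\operatorname{supp}\chi$ we have
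\begin{equation}\label{ell}
|e^{i\theta}|\asymp|e^{ik\ell}|,\qquad \ell\asymp\ell_0+t|k|^2\gtrsim t(r+|k|)^2,\qquad|\nabla\ell|\lesssim t|k| .
\end{equation}
Define $g(k)\in\mathcal S_k$ for all $k\in\C$ by
\begin{equation}\label{g}
\mathbf g=(g(-k),g(k))=\chi\,\h_{\ell(k)}+(1-\chi)(T\psi_-,\psi_+),\qquad\eta\ge0 .
\end{equation}
There is no jump on $\R$. Points of $\C^+$ where $0<\chi<1$ are regular. There Lemma~\ref{jost} gives $(T\psi_-,\psi_+)=\h_\ell(\I+\mathbf N)$ with $\mathbf N=O_\ell(1/|k\ell|)$, which is small because $|k|\ell\ge\rho$. Hence
\[
\mathbf g=\h_\ell(\I+(1-\chi)\mathbf N),\qquad
\db\mathbf g=\chi\,(\db\h_y+\db\ell\,\partial_y\h_y)|_{y=\ell}-\db\chi\,\h_\ell\mathbf N .
\]
By Lemma~\ref{basis},
\begin{equation}\label{dg}
\db\mathbf g=\mathbf g\,O_\ell\Big(\frac t{d\,\ell^2}+1_\Delta+\frac{|\nabla\chi|}{|k\ell|}\Big).
\end{equation}

Let $k_*=\sqrt{x/4t}$ in case (S), and $k_*=r$ in case (F). Put
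\[
B(k)=\prod_{\kappa_n>k_*}\frac{k-i\kappa_n}{k+i\kappa_n},\qquad
\mathbf f=(f(-k),f(k))=(\Lambda\mathbf g)\,(Be^{i\theta})^{\sigma_3}.
\]
Since $\Lambda$ is entire, $\db\mathbf f=\mathbf f\V$ away from the poles. By \eqref{ell} and \eqref{dg},
\begin{equation}\label{V}
|\V|\le\frac C{(r+|k|)^2(\ell_0+t|k|^2)}+V_\Omega,\qquad\|V_\Omega\|_\infty\lesssim1,\quad\|V_\Omega\|_1\lesssim\epsilon^2,
\end{equation}
where $V_\Omega$ is supported in small fixed discs around $\Omega$. In particular $\|V_\Omega\|_*\lesssim\epsilon$.

Only eigenvalues with $\kappa_n>r$ produce poles, and we now remove these. Let $\chi_n$ be a fixed bump function rescaled to $D_n$ and equal to $1$ near $i\kappa_n$. For $k\in D_n$ make the replacement
\begin{align*}
f(-k)&\mapsto f(-k)-\frac{i\gamma_n\chi_n(k)}{k-i\kappa_n}f(k),&\gamma_n&=c_n^2B(i\kappa_n)^2e^{2i\theta(i\kappa_n)},&&r<\kappa_n\le k_*,\\
f(k)&\mapsto f(k)-\frac{i\gamma_n\chi_n(k)}{k-i\kappa_n}f(-k),&\gamma_n&=-\frac{e^{-2i\theta(i\kappa_n)}}{c_n^2B'(i\kappa_n)^2},&&\kappa_n>k_*.
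\end{align*}
By \eqref{res} the new $f$ is locally Lipschitz on $\C$. It satisfies $\db\mathbf f=\mathbf f\V$, where $\V$ has acquired entries of size $O(\gamma_n/\kappa_n^2)$ on $\pm D_n$. Here
\begin{equation}\label{gam}
0<\gamma_n\asymp\kappa_n\exp\{\mp2\kappa_n(x-4\kappa_n^2t)\},
\end{equation}
with the upper sign when $\kappa_n\le k_*$.

\begin{lemma}\label{recon}
The function $f$ is bounded, $f=1+\mathcal C\db f$, and
\begin{equation}\label{q}
q(x,t)=4f_2-2f_1^2,\qquad f_j=\frac1\pi\int k^{j-1}\,\db f\,dA .
\end{equation}
\end{lemma}

\begin{proof}
Fix $(x,t)$. By \eqref{high} and Lemma~\ref{jost}, $f\to1$ at infinity outside the two sectors $|\eta|<|k|\sin\frac\pi8$. Inside them $f=O(e^{C|k|^3})$, because $\ell=O(|k|^2)$.

Since $\V=O(|k|^{-4})$, for large $L$ a Neumann series solves $\mathbf Y=\I+\mathcal C(\mathbf Y\V1_{|k|>L})$. The solution is close to $\I$ and tends to $\I$ at infinity. Then $\mathbf f\mathbf Y^{-1}$ is holomorphic for $|k|>L$, has order at most $3$, and is bounded outside two sectors of opening $\pi/4<\pi/3$. By the Phragm\'en--Lindel\"of principle it is bounded, so it has a limit at infinity. Thus $f\to1$ in all directions, and $f=1+\mathcal C\db f$.

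It follows that $f=1+f_1/k+f_2/k^2+o(k^{-2})$. Comparing $f(k)f(-k)$ with \eqref{high} gives \eqref{q}.
\end{proof}

\section{Proof of Theorem \ref{sol}}\label{s7}

We are in case (S). Put $N=k_*x=\frac12(x^3/t)^{1/2}$. At most one index $n$ has $|\kappa_n/k_*-1|<c_0$; call it \emph{active}. All other indices satisfy $|x-4\kappa_m^2t|\gtrsim x+\kappa_m^2t$. By \eqref{gam}, their contributions to $\V$ obey \eqref{V}. Their solitons add up to $O(\sum_m\kappa_m^2e^{-c\kappa_mx})=O(x^{-2})$, which is within the claimed error.

Write $\V=\V_0+\V_1$, where $\V_0$ is the active term, or $0$ if there is none. Correspondingly write $\db f=\mathcal V_0f+\mathcal V_1f$. Integrating \eqref{V} gives
\begin{equation}\label{V1}
\begin{gathered}
\|\V_1\|_*\lesssim\rho^{-1}+\epsilon,\qquad\int|\V_1|\,dA\lesssim\frac{\log N}x,\qquad\int|k||\V_1|\,dA\lesssim\frac{k_*}x,\\
\sup_{k\in\pm D_n}\int\frac{|\V_1(z)|}{|k-z|}\,dA(z)\lesssim\frac{\log N}N\quad\text{for active }n .
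\end{gathered}
\end{equation}

Consider the equation $f^0=c+\mathcal C\mathcal V_0f^0$. Undoing the replacement in $\pm D_n$ turns a solution into a rational function with one pole. The residue condition forces this function to be
\[
c\Big(1\mp\frac{i\gamma_n}{(1+\Gamma_n)(k\pm i\kappa_n)}\Big),\qquad\Gamma_n=\frac{\gamma_n}{2\kappa_n}.
\]
So $1-\mathcal C\mathcal V_0$ is injective on bounded continuous functions. After rescaling $k$ by $\kappa_n$, the compact operator $\mathcal C\mathcal V_0$ depends only on the sign and, continuously, on $\Gamma_n\in[0,C]$. Hence $(1-\mathcal C\mathcal V_0)^{-1}$ is uniformly bounded. For $c=1$, formula \eqref{q} applied to $f^0$ yields $-8\kappa_n^2\Gamma_n/(1+\Gamma_n)^2$. For either sign this is the $n$th soliton of the theorem.

Take $\rho$ and then $C_1$ large. By \eqref{V1}, $\|f\|_\infty\lesssim1$. With $v=\mathcal C\mathcal V_1f$ we have
\[
f-f^0=v+(1-\mathcal C\mathcal V_0)^{-1}\mathcal C\mathcal V_0v,
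\]
so $f-f^0=O(\log N/N)$ on $\pm D_n$. Since $\int|\V_0|\,dA\lesssim k_*$, we get
\[
|f_1^0|\lesssim k_*,\qquad|f_1-f_1^0|\lesssim\frac{\log N}x,\qquad|f_2-f_2^0|\lesssim\frac{k_*\log N}x .
\]
As $k_*/x=\frac12(xt)^{-1/2}$, the estimate follows from \eqref{q}. The last assertion of the theorem is Lemma~\ref{low}(3). \qed

\section{The model RHP}\label{s8}

In this section $\theta=KX+4K^3\tau$ with $X\in\R$ and $\tau>0$. Let $\Pi$ be $\overline{\C^+}\setminus\{0\}$ with the discs $|K-iK_n|<c_0K_n$ removed. Put
\[
B_\infty(K)=\prod_{K_n>1}\frac{K_n+iK}{K_n-iK}.
\]

\noindent\textbf{Model RHP.} Given a constant $c$, find $F$ holomorphic and $G$ meromorphic in $\C^+$, both continuous up to $\R\setminus\{0\}$, such that:
\begin{enumerate}
\item $G(K)=F(-K)+R_\infty(K)F(K)$ for $K\in\R\setminus\{0\}$;
\item $G$ has at most simple poles, at the points $iK_n$, with residues $iC_n^2F(iK_n)$;
\item $e^{-i\theta}F$ and $e^{i\theta}G$ are bounded in $\Pi$;
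\item $e^{-i\theta}F=cB_\infty+O(1/K)$ as $K\to\infty$ in $\Pi$.
\end{enumerate}
For the solution with $c=1$ set
\begin{equation}\label{Q}
Q(X,\tau)=\lim_{K\to\infty,\ \arg K=\pi/4}2K^2(FG-1).
\end{equation}
Changing the threshold $1$ in $B_\infty$ multiplies it by $\pm1+O(1/K)$. This affects only the sign of $(F,G)$.

\begin{lemma}\label{van}
If $c=0$, then $F=G=0$.
\end{lemma}

\begin{proof}
The function $e^{i\theta}B_\infty G$ is holomorphic and bounded in $\C^+\cap\{|K|>2\}$. By (1) it is $O(1/K)$ on $\R$, and so it is $O(1/K)$ throughout by Phragm\'en--Lindel\"of. Thus $G(K)\overline{F(-\bar K)}$ is bounded in $\Pi$ and is $O(K^{-2})$ at infinity. Integrate it around half-annuli whose arcs lie in $\Pi$ and tend to $0$ and $\infty$. This gives
\[
\int_\R G(K)\overline{F(-K)}\,dK=-2\pi\sum_nC_n^2|F(iK_n)|^2\le0 .
\]
By (1), the real part of the left side is $\frac12\int_\R\big(|G|^2+(1-|R_\infty|^2)|F|^2\big)dK$. Since $|R_\infty|\le1$, we get $G=0$.

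Now $F(-K)$ continues from the lower half-plane across $K>0$ as $-R_\infty(K)F(K)$. By (3) the continuation is bounded in $|\arg K|\le\pi/4$ and is $O(e^{-c'|K|^3})$, $c'>0$, on the two boundary rays. As a function of $K^2$ it is bounded in a half-plane and has divergent logarithmic integral. It therefore vanishes.
\end{proof}

\begin{lemma}\label{exist}
The model RHP has a unique solution, and $Q$ is analytic in $(X,\tau)$.
\end{lemma}

\begin{proof}
Continue \eqref{Rinf} analytically into the sectors $0\le\im K\le|K|\sin\frac\pi8$. There Hankel's expansion gives, for large $|K|Y$,
\begin{equation}\label{hankel}
(\Phi-R_\infty\Psi,\Psi)=\mathbf H_Y\big(\I+O_Y(1/|KY|)\big).
\end{equation}
For $K\in\Pi$ with $\im K\ge|K|\sin\frac\pi{16}$, the same estimate holds for $(\Phi,\Psi)$.

Repeat the construction of Section~\ref{s6} with a row $\mathbf g$ that is independent of $(X,\tau)$. Take $\mathbf g=\mathbf H_1$ in a large disc. Outside a slightly larger disc take $\mathbf g=(\Phi-\chi_0R_\infty\Psi,\Psi)$, where $\chi_0$ is the angular part of $\chi$. Interpolate radially on the ring between them, chosen to miss the discs about the poles. Conjugate by the Blaschke product over the outer poles, and remove these poles as before.

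The resulting $\V$ is holomorphic in $(X,\tau)$ near each real point with $\tau>0$, and there it is $O(e^{-c'|K|^3})$. So $\mathcal C\mathcal V$ is a holomorphic family of compact operators on bounded continuous functions.

Let $f=c+\mathcal C\mathcal Vf$. Undoing the construction expresses $f$ through a functional $\Lambda^\infty$ on $\mathcal B_K$. This functional is even in $K$, holomorphic for $K\neq0$, and $O(1/K)$ at $0$. Hence it is entire. Then $(G,F)=\Lambda^\infty(\Phi,\Psi)$ solves the model RHP; boundedness near $0$ holds because the data of $\Phi,\Psi$ at $Y=1$ are bounded in $\Pi\cap\{|K|<1\}$. By Lemma~\ref{van}, $1-\mathcal C\mathcal V$ is injective, hence invertible. This gives existence, and $Q=4f_2-2f_1^2$ is analytic.
\end{proof}

\section{Proof of the main theorem}\label{s9}

\subsection*{Convergence}
Let $\lambda_j\to\infty$ be admissible and let $(X_j,\tau_j)\to(X,\tau)$ with $\tau>0$. We claim that
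\begin{equation}\label{conv}
\lambda_j^2\,q(\lambda_jX_j,\lambda_j^3\tau_j)\to Q(X,\tau).
\end{equation}
Use case (F) with $r=\rho/\lambda_j$ and a fixed rescaled cutoff. Here $\rho$ is chosen so that the rescaled ring misses the closed limiting discs. By \eqref{gam}, all pole terms obey \eqref{V}. Put $M_j=\|f\|_\infty\ge1$ and $f^j(K)=f(K/\lambda_j)/M_j$. Then
\[
f^j=M_j^{-1}+\mathcal C\db f^j,\qquad|\db f^j|\le C(1+|K|)^{-4}+V^j,
\]
where
\[
\|V^j\|_*\lesssim\epsilon\to0,\qquad\int(1+|K|)V^j\,dA\lesssim\lambda_j^2\epsilon^2\lesssim\lambda_j^{-1}\to0 .
\]
Cauchy transforms of functions bounded by $C(1+|K|)^{-4}$ are equicontinuous and uniformly $O(1/K)$. So along a subsequence $M_j^{-1}\to c$ and $f^j\to f^\infty$ uniformly on $\C$. The two moments in \eqref{q} converge as well, and
\[
\|f^\infty\|_\infty=1,\qquad f^\infty=c+f^\infty_1/K+f^\infty_2/K^2+o(K^{-2}).
\]

By \eqref{lac} and Lemma~\ref{low}, with suitable signs $\pm B(K/\lambda_j)\to B_\infty$, taken with threshold $\rho$. On every large circle missing the discs, $\mathbf g$ converges uniformly to a basis $\mathbf g^\infty$ of $\mathcal B_K$. Hence the entire functionals $\pm\Lambda/M_j$ converge on these circles. By the maximum principle they converge locally uniformly to an entire functional $\Lambda^\infty$.

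Put $(G,F)=\Lambda^\infty(\Phi,\Psi)$. Conditions (1) and (2) of the model RHP, and (3) for bounded $K$, are inherited from $(\Phi,\Psi)$. For large $K\in\Pi$ outside the sectors,
\[
(G,F)(B_\infty e^{i\theta})^{\sigma_3}=\mathbf f^\infty .
\]
Inside the sectors, $\mathbf g^\infty=\mathbf H_Y(\I+O_Y(1/|KY|))$ with $Y=\im\theta/\im K\asymp|K|^2$. So \eqref{hankel} gives
\[
(G-R_\infty F,F)(B_\infty e^{i\theta})^{\sigma_3}=\mathbf f^\infty\big(\I+O(|K|^{-3})\big).
\]
Since $|e^{i\theta}|\le1$ there, (3) and (4) follow.

If $c=0$, Lemma~\ref{van} gives $\Lambda^\infty=0$. Then $f^\infty=0$, a contradiction. So $c>0$, and $(F,G)/c$ is the normalized solution. Now \eqref{q} and \eqref{Q} give \eqref{conv} along the subsequence. The limit is unique, so \eqref{conv} holds for the whole sequence.

Thus $\lambda^2q(\lambda X,\lambda^3\tau)\to Q$ locally uniformly. It follows that $Q$ is real, solves KdV, and satisfies
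\begin{equation}\label{scale}
\lambda^2Q(\lambda X,\lambda^3\tau)=Q(X,\tau)\quad\text{for all admissible }\lambda .
\end{equation}
Choosing an admissible $\lambda\asymp t^{1/3}$ proves the first assertion of Theorem~\ref{front}.

\subsection*{The case $\mu\ge-\frac14$}
By \eqref{scale}, $Q$ is self-similar. Normalize $\Lambda^\infty$ by $c=1$. For $E\in\mathcal B_K$, the function $\Lambda^\infty E$ of $(X,\tau)$ is a locally uniform limit of rescaled solutions of \eqref{lax}. The first equation in \eqref{lax} makes the convergence $C^1$ in $X$, and the second then passes to the limit in distributions. So $\Lambda^\infty E$ solves \eqref{lax} for $Q$, and Wronskians are preserved.

Consequently $\phi=\lim_{K\to0}\varkappa^{-1/2-\nu}\Lambda^\infty J_+$ is a nonzero solution of \eqref{lax} at zero energy. Since $\beta$ is constant, uniqueness shows that $\Lambda^\infty J_+=G-\beta F$ is invariant under $(X,\tau,K)\mapsto(\lambda X,\lambda^3\tau,K/\lambda)$. Therefore
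\[
X\phi_X+3\tau\phi_\tau=(\tfrac12+\nu)\phi .
\]
At $3\tau=1$, by \eqref{lax}, this reads $v\phi'=(v'/2+\nu)\phi$. Substituting in $\phi''=U\phi$ gives \eqref{p34}.

\subsection*{The case $\mu<-\frac14$}
Periodicity is \eqref{scale}. Pass to the limit in the scale-invariant estimate of Theorem~\ref{sol}, using Lemma~\ref{low}(3). With $X_n=\lim_j\lambda_0^jx_{n+2j}$ we get, for $X\ge C_1\tau^{1/3}$,
\[
\Big|Q(X,\tau)+2\sum_{n\in\mathbb Z}K_n^2\operatorname{sech}^2\big(K_n(X-4K_n^2\tau-X_n)\big)\Big|\le C\,\frac{\log(X^3/\tau)}{\sqrt{X\tau}} .
\]
So for $b>0$, $Q(b\tau,\tau)$ has a nonzero limit as $\tau\to\infty$ exactly when $b\in\{4K_n^2\}$. This set is not invariant under all dilations, so $\mathcal U$ depends on its second variable. By analyticity, the set of $X$ for which $\mathcal U(X,\cdot)$ is constant is discrete. \qed

\section{Partial transmission coefficient and proof of Theorem \ref{rad}}\label{s10}

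Constants now depend on $c_*$ but not on $k_0$, $t$ or $\rho$. The symbol $o(1)$ refers to $tk_0^3\to\infty$ with $\rho$ fixed.

\subsection*{Scattering near $k_0$}
Define $\mathbf S_y$ by $\h_{-y}=\h_y\mathbf S_y$. For $y\asymp y_0\asymp1/k_0$ and $|k-k_0|\le ck_0$, this matrix is bounded. For $k_0$ bounded below this follows by compactness, and for small $k_0$ it is Lemma~\ref{low}(4). By Lemma~\ref{basis}, for all $y\ge y_0$ it is then bounded and holomorphic in $|k-k_0|\le c/y$. Cauchy's estimate and Lemma~\ref{jost} give, on a smaller disc of this form,
\begin{equation}\label{S}
\mathbf S_y(k)=\mathbf S+O\Big(y|k-k_0|+\frac1{k_0y}\Big),\qquad
\mathbf S=\mat{1/T}{\bar R/\bar T}{R/T}{1/\bar T}(k_0).
\end{equation}
They also give $1/T(k)=(\mathbf S_y)_{11}+O(1/k_0y)$ for $\eta\ge0$. Take $y=(k_0|k-k_0|)^{-1/2}$. On a small upper half-disc $|k-k_0|\le c'k_0$ we obtain
\[
|T|\asymp1,\qquad |T(k)-T(k_0)|\lesssim|k/k_0-1|^{1/2}.
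\]
In particular $a$ is bounded. Boundedness of $\mathbf S_{y_0}$ now yields \eqref{rbound}, so \eqref{match} holds in this half-disc too.

\subsection*{The partial transmission coefficient}
Let $B_1$ be the Blaschke product over $\kappa_n>k_0/2$. Let $\Sigma$ be the upper semicircle from $k_0$ to $-k_0$, and let $\varsigma$ be the sign of $(TB_1)(ik_0)$. By the last estimate and Lemma~\ref{low}(4), the branch of $\log(\varsigma TB_1)$ that is real at $ik_0$ is bounded and H\"older continuous in $k/k_0$ on $\Sigma$, uniformly in $k_0$. Put
\[
J(k)=\frac1{2\pi i}\int_\Sigma\log(\varsigma TB_1)(z)\Big(\frac1{z-k}-\frac1{z+k}\Big)dz .
\]
Define $B=B_1e^J$ for $|k|>k_0$ and $\tilde B=\varsigma e^J$ for $|k|<k_0$. By the Plemelj formulas, $B$ continues into the upper half of the disc $|k|<k_0$ as $\tilde B/T$. Also $B(-k)=1/B(k)$ and $B(\infty)=1$. So $1/B$ plays the role of the partial transmission coefficient of \cite{GT,Ry}, but it involves no real values of $T$ except $T(\pm k_0)$.

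The endpoint behavior of Cauchy integrals shows that $|e^J|\asymp1$ and that
\begin{equation}\label{Bloc}
B(k)\Big(\frac{k-k_0}{2k_0}\Big)^{ia}\longrightarrow e^{-i\vartheta}\qquad\text{uniformly as }k/k_0\to1 .
\end{equation}
This defines $\vartheta$. It is real because $|B|=1$ for $k>k_0$. The function $B$ vanishes at every $i\kappa_n$, and $|B'(i\kappa_n)|\asymp1/\kappa_n$ by Lemma~\ref{low}(4).

\subsection*{Deformation}
Let
\[
\ell=x+4t(3\xi^2-\eta^2),\qquad\epsilon=t^{-1/2},\qquad r\asymp\rho/|x|,\qquad\delta=\dist(k,\{0,\pm k_0\}),
\]
and let $z=\sqrt{48tk_0}\,(k-k_0)$. Define $\chi$ as in Section~\ref{s6}, with $|\eta|/\delta$ in place of $|\eta|/|k|$. On its support $|\ell|\asymp t|k^2-k_0^2|$, and $\ell$ has the sign of $|\xi|-k_0$. Outside the disc $|z|<\rho$ and its mirror image put, for $\eta\geq0$,
\[
\mathbf f^{\rm out}=\Lambda\big[\chi\,\h_\ell\hat B^{\sigma_3}+(1-\chi)(T\psi_-,\psi_+)B^{\sigma_3}\big]e^{i\theta\sigma_3},
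\]
where $\hat B=B$ for $\ell>0$ and $\hat B=\tilde B$ for $\ell<0$. Note that $(T\psi_-,\psi_+)B^{\sigma_3}=(\psi_-,T\psi_+)\tilde B^{\sigma_3}$, so \eqref{match} applies for both signs of $\ell$. Remove all poles with $\kappa_n>r$ by the second replacement of Section~\ref{s6}. The derivation of \eqref{V} now gives, for $\xi\ge0$,
\[
|\V|\lesssim\frac1{t(r+\delta)(r+|k|)|k^2-k_0^2|}+\frac{e^{-c|z|^2}}{|k-k_0|}+V_\Omega,
\]
and symmetrically for $\xi\le0$. Over the outer region we thus have
\begin{equation}\label{Vrad}
\|\V\|_*\lesssim\rho^{-1}+o(1),\qquad\int(k_0+|k|)|\V|\,dA\lesssim\frac{\log(tk_0^3)}{tk_0}+e^{-c\rho^2}\sqrt{\frac{k_0}t}.
\end{equation}

\subsection*{The cross}
We recall the parabolic cylinder solution \cite{DZ}, \cite[Appendix A]{KT}. Let $|\varrho|^2=1-e^{-2\pi a}$ and $\mathbf D=(z^{ia}e^{-iz^2/4})^{\sigma_3}$. On the rays $\arg z=-\frac\pi4,\frac\pi4,\frac{3\pi}4,-\frac{3\pi}4$, oriented from left to right, let $\mathbf J$ be respectively
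\[
\mat1{-\bar\varrho}01,\quad\mat10\varrho1,\quad\mat1{-\bar\varrho e^{2\pi a}}01,\quad\mat10{\varrho e^{2\pi a}}1 .
\]
There is a bounded matrix $\mathbf M$ of determinant one, holomorphic off the rays, with $\mathbf M_+=\mathbf M_-\mathbf D\mathbf J\mathbf D^{-1}$. Uniformly for bounded $a$,
\[
\mathbf M=\I+\frac{\mathbf M_1}z+O(z^{-2}),\quad\mathbf M_1=\mat0{-ib}{i\bar b}0,\quad b=\sqrt a\,e^{i(\pi/4-\arg\varrho+\arg\Gamma(ia))}.
\]

Put $\varpi=8tk_0^3-\frac a2\log(192tk_0^3)+\vartheta$ and $\varrho=R(k_0)e^{-2i\varpi}$. On the annulus $\rho\le|z|\le2\rho$, \eqref{Bloc} gives $(Be^{i\theta})^{\sigma_3}=e^{-i\varpi\sigma_3}\mathbf D^{-1}(\I+o(1))$. Let $y_1=(tk_0)^{1/2}$. Use Lemmas~\ref{basis} and~\ref{jost}, and \eqref{S} with $y=(y_1/k_0)^{1/2}$. On the annulus they give
\[
\mathbf f^{\rm out}=(\Lambda\h_{y_1})\,\mathbf Z\,\big(\I+O(e^{-c\rho^2})+o(1)\big),\qquad\mathbf Z=\mathbf Ce^{-i\varpi\sigma_3}\mathbf D^{-1}.
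\]
In the right, upper and lower sectors cut out by the rays, and in the upper and lower halves of the left sector, $\mathbf C$ equals respectively
\[
\I,\qquad\mat10R1,\qquad\mat1{\bar R}01,\qquad\mathbf ST^{\sigma_3},\qquad\mathbf S\bar T^{-\sigma_3},
\]
with $R,T$ evaluated at $k_0$. The term $O(e^{-c\rho^2})$ accounts for moving the transitions of $\chi$ to the rays.

Multiplication shows that $\mathbf Z$ has the same jumps as $\mathbf M$, and no jump on the negative axis. So $\mathbf f^{\rm in}=(\Lambda\h_{y_1})\mathbf Z\mathbf M^{-1}$ is holomorphic in $|z|\le2\rho$. Let $\chi_1(|z|/\rho)$ rise from $0$ to $1$ across the annulus. Set $\mathbf f=(1-\chi_1)\mathbf f^{\rm in}+\chi_1\mathbf f^{\rm out}$, and extend it near $-k_0$ by symmetry. On the annulus,
\[
\db_z\mathbf f=\mathbf f\,\big(z^{-1}\db_z\chi_1\,\mathbf M_1+O(\rho^{-3})+o(1)\big).
\]

The proof of Lemma~\ref{recon} applies unchanged to this $\mathbf f$. With \eqref{Vrad} it gives $f=1+O(1/\rho)+o(1)$. Since $\frac1\pi\int z^{-1}\db_z\chi_1\,dA(z)=1$, the annuli at $k_0$ and $-k_0$ contribute to $f_1$ the amounts $-ib/\sqrt{48tk_0}$ and $-i\bar b/\sqrt{48tk_0}$, up to errors $(O(1/\rho)+o(1))/\sqrt{tk_0}$. Therefore
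\[
f_1^2=O\Big(\frac1{tk_0}\Big),\qquad f_2=\frac{2k_0}{\sqrt{48tk_0}}\big(\im b+O(1/\rho)+o(1)\big).
\]
By \eqref{q}, $q=\sqrt{4k_0/3t}\,\big(\im b+O(1/\rho)+o(1)\big)$. Since $\rho$ is arbitrary, Theorem~\ref{rad} follows. \qed

\section{Concluding remarks}\label{s11}

1. Three parts of the half-plane are not covered here. They are the neighborhoods of the resonant rays $x=-12\omega_j^2t$, the far tail $x/t\to-\infty$, and, when $\mu\ge-\frac14$, the zone $t^{1/3}\ll-x\ll t$. In the last zone we expect a collisionless shock for generic data. We also give no rate in Theorems~\ref{front} and~\ref{rad}.

2. The front depends on $q_0$ only through $\nu$ and $\mathsf M$. By \eqref{beta} it depends on $\nu$ alone if $\nu=0$, or if $0<\nu<\frac12$ and $m_3\ne0$. Embedded eigenvalues at the energies $\omega_j^2$ are allowed throughout.

3. The mechanism is the effective potential $\mu/y^2$ in \eqref{sys}. Heuristically, the oscillations of the right tail travel to the left and leave this mean field behind. It has exactly the scaling of the KdV equation, so it affects the front at leading order for all time.

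\end{document}
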